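\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\begin{document}

\title[Endpoint regularity with a force]{Endpoint regularity of solutions to scalar conservation laws with a force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the endpoint regularity of entropy solutions to scalar conservation laws with an integrable force, in every dimension. For smooth fluxes that are non-degenerate with exponent $\alpha$, and for one-dimensional power laws, bounded solutions belong locally to $B^{\alpha/(1+\alpha)}_{p,\infty}$ for every $p<1+1/\alpha$. So do the velocity averages of unbounded solutions. Neither exponent can be improved, and at $p=1+1/\alpha$ the estimate can fail by more than any power of a logarithm. The proof combines a nonlinear Calder\'on--Zygmund decomposition of the force with an induction on the dimension, based on rearranging the translates of a solution.
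\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be the entropy solution of
\begin{equation}\label{eq:scl}
\partial_tu+\dv_x A(u)=S\quad\text{on }(0,T)\times\R^n,\qquad u(0)=u_0,
\end{equation}
where $u_0$ and $S$ are merely integrable and $a=A'$ is locally Lipschitz. We ask exactly how much regularity the nonlinearity of $A$ imposes on $u$. As $u$ may be unbounded, we understand \eqref{eq:scl} in the kinetic sense of \cite[Appendix A]{GL} and study the velocity averages
\[
\bar f=\int(\one_{0<v<u}-\one_{u<v<0})\,\phi(v)\,dv=\int_0^u\phi(v)\,dv,\qquad\phi\in C_c^\infty(\R).
\]
If $u$ is bounded, then $\bar f=u$ for a suitable $\phi$.

Put $d=n+1$, $z=(t,x)$, $F(v)=(v,A(v))$ and $b=F'=(1,a)$. The usual measure of nonlinearity is an exponent $\alpha\in(0,1]$ such that, on each bounded interval $I$,
\begin{equation}\label{H1}\tag{H1}
\sup_{|\xi|=1}\big|\{v\in I:|b(v)\cdot\xi|\le\delta\}\big|\lesssim\delta^\alpha\qquad\forall\delta>0.
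\end{equation}
Under \eqref{H1}, Lions, Perthame and Tadmor \cite{LPT} obtained every order of differentiability $s<\alpha/(2+\alpha)$ from an averaging lemma. Gess and Lamy \cite{GL} improved on this for fluxes with isolated degeneracies by using the sign of the entropy dissipation. For $n=1$ and $A(v)=|v|^{\ell+1}$, where $\alpha=1/\ell$, they proved
\begin{equation}\label{eq:GL}
\bar f\in W^{s,1}_{loc}\qquad\forall s<\min\Big(\frac13,\frac1{\ell+1}\Big).
\end{equation}
Their general theorem has integrability exponents below $2$. For the multidimensional Burgers equation, $a(v)=(v,\dots,v^n)$, it gives $s<1/(2n+1)$.

If the sign of the dissipation is ignored, the optimal order for $A(v)=|v|^{\ell+1}$ is $1/(\ell+2)$, see \cite{COW,DW,GP}. For the one-dimensional Burgers equation with a measure source, Ancona, Marconi and Talamini \cite{AMT} recently used the sign to improve the Besov estimate of \cite{GP}. H\"older estimates for continuous isentropic solutions with a bounded force are proved in \cite{ACCM}. In the model cases our results read as follows.

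\begin{prop}\label{prop:model}
Let either $n=1$ and $a(v)=|v|^\ell$ or $\sgn(v)|v|^\ell$ with a real $\ell\ge1$, or $a(v)=(v,\dots,v^n)$ and $\ell=n$. If $u_0$ and $S$ are integrable, then
\[
\bar f\in B^{\frac1{\ell+1}}_{p,\infty,loc}((0,T)\times\R^n)\qquad\forall p\in[1,\ell+1).
\]
This is false for $p=\ell+1$, and the order $1/(\ell+1)$ cannot be raised for any $p$.
\end{prop}

For general fluxes we need, besides \eqref{H1}, that $b$ looks like a polynomial curve at small scales, except near isolated points. Call a continuous curve $b_\infty:\R\to\R^d$ \emph{non-degenerate} if $\{b_\infty\cdot\xi=0\}$ is a null set for each $\xi\ne0$. We assume:
\begin{itemize}
\item[(H2)] There are a locally finite set $Z\subset\R$ and an integer $N$ with the following property. If $(v_j)$ is bounded and $\delta_j\to0^+$, then along a subsequence there are invertible matrices $L_j$ such that
\[
b_j=L_j^{-1}b(v_j+\delta_j\,\cdot)
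\]
is bounded in $W^{1,\infty}_{loc}(\R)$ and converges locally uniformly to a non-degenerate curve $b_\infty$. If $\dist(v_j,Z)/\delta_j\to\infty$, then $b_\infty$ is a polynomial of degree at most $N$.
\end{itemize}

\begin{example}\label{ex:H2}
(1) If $a\in C^N$ for an integer $N\ge1/\alpha$, then \eqref{H1} implies (H2) with $Z=\emptyset$. Indeed, $b,b',\dots,b^{(N)}$ span $\R^d$ at every point, since otherwise some $b\cdot\xi$ would be $o(\delta^N)$ on intervals of length $\delta$. Write $\pi_N(v)=(1,v,\dots,v^N)$. Taylor's formula gives $b(v_j+\delta_j\cdot)=\Pi_j\pi_N+o(\delta_j^N)$ in $C^1_{loc}$, where the $d$ singular values of $\Pi_j$ are $\gtrsim\delta_j^N$. For $L_j=(\Pi_j\Pi_j^{\top})^{1/2}$ the matrices $L_j^{-1}\Pi_j$ have orthonormal rows, so a subsequence has a surjective limit.

(2) The power laws of Proposition \ref{prop:model} satisfy (H2) with $Z=\{0\}$ and $N=1$. If $v_j/\delta_j$ is bounded, take $L_j=\mathrm{diag}(1,\delta_j^\ell)$. If $|v_j|/\delta_j\to\infty$, use that $(a(v_j+\delta_jv)-a(v_j))/(\delta_ja'(v_j))\to v$ in $C^1_{loc}$.
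\end{example}

Our basic estimate is local and allows the force to be a measure. Let
\[
\Phi(u,k)=\sgn(u-k)(F(u)-F(k)).
\]
A bounded function $u$ on an open subset of $\R^d$ is a \emph{solution with force $S$} if $\dv\Phi(u,k)\le\sgn(u-k)S$ for all $k\in\R$, and a \emph{free solution} if $S=0$. It has \emph{defect} $\mu$, where $\mu\ge0$ is a Radon measure, if
\[
\dv\Phi(u,k)\le\mu\qquad\forall k\in\R.
\]
We write $\Delta_hu=u(\cdot+h)-u$ and $p_*=1+1/\alpha$.

\begin{thm}\label{thm:level}
Assume \eqref{H1} and {\rm(H2)}. Let $O\subset\R^d$ be open and let $u\in L^\infty(O)$ have a defect. For every compact $\mathcal K\subset O$ and $q\in(0,1)$ there is $C$ such that
\begin{equation}\label{eq:level}
\big|\{z\in\mathcal K:|\Delta_hu(z)|>\lambda\}\big|\le C\Big(\frac{|h|}{\lambda^{p_*}}\Big)^q
\end{equation}
for all $\lambda>0$ and $|h|<\dist(\mathcal K,\partial O)$.
\end{thm}

The right-hand side depends only on $|h|/\lambda^{p_*}$. The restriction $q<1$ therefore costs integrability but no derivatives.

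To prove \eqref{eq:level} we measure the set of points near which $u$ oscillates by more than $\delta$, on a box adapted to the flux at amplitude $\delta$. A covering and compactness argument, modelled on that of Caffarelli and Peral \cite{CP} for elliptic equations, deduces a bound for this set from a better bound for blow-up limits. These limits are free solutions with polynomial flux, and we treat them by induction on the degree. After a further blow-up, the translates of a solution in the most degenerate direction can be sorted by size without violating the entropy condition. The sorted solutions are $BV$ in that direction, so their blow-ups have one variable less. The force is handled by a penalized problem, which replaces it by a bounded force without increasing its mass.

\begin{thm}\label{thm:scl}
Assume \eqref{H1} and {\rm(H2)}. Let $u$ be the entropy solution of \eqref{eq:scl} with $u_0\in L^1(\R^n)$ and $S\in L^1((0,T)\times\R^n)$. Then, on $(0,T)\times\R^n$, every velocity average satisfies \eqref{eq:level}, and
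\begin{align*}
\bar f&\in B^{\frac\alpha{1+\alpha}}_{p,\infty,loc}&&\text{for }1\le p<p_*,\\
\bar f&\in W^{s,p}_{loc}&&\text{for }p_*\le p<\infty,\ s<1/p.
\end{align*}
If $u$ is bounded, the same holds for $u$.
\end{thm}

\begin{example}
For $A(v)=\sin v$, bounded solutions lie in $B^{1/3}_{p,\infty,loc}$ for all $p<3$. The result of \cite{GL} is $W^{s,p}_{loc}$ with $s<1/3$ and $p\le3/2$.
\end{example}

Say that the exponent $\alpha$ is \emph{attained} if, for some $v_0$ and some unit vector $\xi$, the function $g(v)=\xi\cdot b(v_0+v)$ satisfies $g(0)=0$ and $g'(v)\sim v^{1/\alpha-1}$ for small $v>0$. This is the case in Proposition \ref{prop:model}, with $\alpha=1/\ell$. It is also the case for the best exponent of any smooth flux. That exponent is $1/\ell$, where $\ell$ is the least integer such that $b,\dots,b^{(\ell)}$ span $\R^d$ everywhere (cf.\ \cite{BJ}).

\begin{thm}\label{thm:sharp}
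In each of the following cases there is a bounded entropy solution $u$ of \eqref{eq:scl}, with $u_0=0$ and $S\in L^1$, that has the stated property.
\begin{enumerate}
\item If $\alpha$ is attained: $u\notin W^{s,1}_{loc}$ for every $s>\alpha/(1+\alpha)$.
\item If $\alpha$ is attained: $u\notin B^{\alpha/(1+\alpha)}_{p_*,\infty,loc}$.
\item If $a(v)=(v,\dots,v^n)$ and $n\ge51$: for some compact set $\mathcal K$, some $c>0$ and some sequence $0\ne h_j\to0$,
\[
\int_{\mathcal K}|\Delta_{h_j}u|^{n+1}\,dz\ge|h_j|\exp\Big(c\sqrt{\log(1/|h_j|)}\Big).
\]
\end{enumerate}
\end{thm}

Proposition \ref{prop:model} is contained in Theorems \ref{thm:scl} and \ref{thm:sharp}. The construction for (2) loses a single logarithm, which suggests the bound $\int|\Delta_hu|^{p_*}\lesssim|h|\log(1/|h|)$. Part (3) disproves this bound, with any power of the logarithm. Hence \eqref{eq:level} is false in general for $q=1$.

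\begin{rem}
The hypotheses of \cite{GL} allow $C^2$ fluxes that violate (H2), and we say nothing about those. Some assumption beyond \eqref{H1} is necessary: by Remark \ref{rem:rough}, when $1/\alpha\ge3$ is an integer, Theorem \ref{thm:scl} fails for $a\in C^\beta$ with any $\beta<1/\alpha$. We do not decide the borderline $s=1/p$ for $p>p_*$, and we have not optimized the dimension in (3).
\end{rem}

\subsection*{Notation}
From now on $\dv$ and $\nabla$ act in $z\in\R^d$, and $e_n$ is the last coordinate vector. Constants implied by $\lesssim$ and $\sim$ do not depend on the scales $r,\delta$. We write $|E|$ for Lebesgue outer measure and $\vee,\wedge$ for maximum and minimum. For a set $B$ with a centre, $\lambda B$ is the concentric dilate. For $0<s<1$, the space $B^s_{p,\infty,loc}$ is defined by $\|\Delta_hu\|_{L^p(\mathcal K)}\lesssim|h|^s$ on compact sets $\mathcal K$.

\subsection*{Structure of the paper}
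Theorems \ref{thm:level} and \ref{thm:scl} are proved in Section \ref{s:proofs}, and Theorem \ref{thm:sharp} in Section \ref{s:sharp}. Appendix \ref{a:defect} collects elementary facts on entropy inequalities. Appendix \ref{a:compact} adapts two known compactness arguments to varying fluxes.

\section{Proofs of the main results}\label{s:proofs}

We assume \eqref{H1} and (H2), and fix $R\ge1$. Unless stated otherwise, $w$ is a solution with bounded force $S$ on a bounded convex open set $\Omega$, and $|w|\le R$. The points within distance $r$ of $\partial\Omega$ form a set of measure $\lesssim r$ in $\Omega$.

Put $m^k=-\dv F(w\vee k)$. Since $\dv F(w)=S$ and $2F(w\vee k)=F(w)+F(k)+\Phi(w,k)$, we have
\begin{equation}\label{eq:kin}
m^k\ge-|S|\one_{w\ge k},\qquad b(k)\cdot\nabla\one_{w>k}=\partial_km^k.
\end{equation}
Hence, for Lipschitz $\varphi\ge0$ with compact support,
\begin{equation}\label{eq:cacc}
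\int\varphi\,d|m^k|\le\int\!\!\int_k^{w\vee k}|b(v)\cdot\nabla\varphi|\,dv\,dz+2\int_{\{w\ge k\}}\varphi|S|\,dz.
\end{equation}
In particular $\sup_k|m^k|(\Omega)\lesssim1+\|S\|_{L^1}$. If $w$ is free, then also $m^k=\dv F(w\wedge k)$, and the inner integral in \eqref{eq:cacc} may be taken over $(w\wedge k,k)$ instead.

\subsection*{Regular boxes}
Every bounded sequence $(v_j,\delta_j)$ with $\delta_j>0$ has a subsequence along which curves $b_j=L_j^{-1}b(v_j+\delta_j\cdot)$ converge to a non-degenerate limit as in (H2). If $\delta_j\not\to0$, take $L_j=\mathrm{Id}$. We call such a sequence $(b_j)$ a \emph{blow-up sequence}.

For $(v,\delta)$ in a bounded set there is $D\ge2$ such that
\begin{equation}\label{eq:rev}
\sup_{|k-v|\le2\delta}|b(k)\cdot\xi|\le D\Big(\frac1{2\delta}\int_{v-\delta}^{v+\delta}|b(k)\cdot\xi|^2dk\Big)^{1/2}\qquad\forall\xi\in\R^d.
\end{equation}
Indeed, this inequality is invariant under linear changes of $b$. A sequence of counterexamples would thus give a limit with $b_\infty\cdot\xi=0$ on $[-1,1]$ for a unit vector $\xi$. We fix $D$ for the range $|v|,\delta\le30R$.

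Let $K(v,\delta)$ be the interior of the convex hull of $\{\pm b(k):|k-v|\le\delta\}$. Comparing support functions, \eqref{eq:rev} gives $K(v,2\delta)\subset DK(v,\delta)$. So, for $|v|,|v'|,\delta,\delta'\le10R$ and integers $i\ge0$,
\begin{equation}\label{eq:doubling}
K(v',\delta')\subset D^iK(v,\delta)\qquad\text{if }\delta'+|v-v'|\le2^i\delta.
\end{equation}
In the same way \eqref{H1} gives
\begin{equation}\label{eq:ball}
K(v,\delta)\supset\{|h|<c\,\delta^{1/\alpha}\}.
\end{equation}

\begin{defn}
Let $r>0$ and $0<\delta\le1$. A \emph{regular box} of size $(r,\delta)$, centre $z$ and level $v$ is a set $B=z+rK(v,\delta)\subset\Omega$ on which $|w-v|\le\delta$ a.e. The centres of such boxes are called \emph{$(r,\delta)$-regular}. The other points of $\Omega$ form the set $E_w(r,\delta)$, and $V_w(r,\delta)=|E_w(r,\delta)|$.
\end{defn}

Regularity is a closed condition on $(z,w)\in\Omega\times L^1(\Omega)$, which settles the measurability questions below. If $L$ is an invertible matrix, then
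\begin{equation}\label{eq:rescale}
\tilde w(y)=\frac{w(z+rLy)-v}\delta
\end{equation}
is a solution for the curve $L^{-1}b(v+\delta\,\cdot)$. The force and the entropy productions, relative to Lebesgue measure, are multiplied by $r/\delta$. Regular boxes of size $(\tau,\lambda)$ for $\tilde w$ correspond to regular boxes of size $(\tau r,\lambda\delta)$ for $w$.

\begin{lem}\label{lem:cover}
Let $\mathcal B$ be a family of regular boxes of size $(r,\delta)$ and $Y$ the set of their centres. Put $C_1=D^2+2$. With constants depending only on $d$ and $D$:
\begin{enumerate}
\item There are finitely many $B_i\in\mathcal B$ with $Y\subset\bigcup\frac14B_i$ and $\sum|B_i|\lesssim|\bigcup B_i|$.
\item If a measure $\sigma\ge0$ satisfies $\sigma(B)\ge\eta|B|$ for all $B\in\mathcal B$, then $|Y|\lesssim\sigma(\Omega)/\eta$.
\item If $Y\subset E_w(2r,\delta)$, then every $B\in\mathcal B$ lies in $E_w(C_1r,\delta)$.
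\end{enumerate}
\end{lem}

\begin{proof}
If two regular boxes of amplitude $\delta$ meet, their levels satisfy $|v-v'|\le2\delta$, so $K(v,\delta)\subset D^2K(v',\delta)$. For $\lambda\le1$ choose a maximal subfamily with the $\lambda B_i$ disjoint. It is finite by \eqref{eq:ball}, and $Y\subset\bigcup C_1\lambda B_i$. The choices $\lambda=1/(4C_1)$ and $\lambda=1$ give (1) and (2). For (3), let $z$ be the centre of $B$. A regular box of size $(C_1r,\delta)$ and level $v'$ centred in $B$ would contain $z+2rK(v',\delta)$, and $z$ would be $(2r,\delta)$-regular.
\end{proof}

Large amplitudes are controlled by the total dissipation, much as in \cite{DOW,Si}.

\begin{lem}\label{lem:large}
If $\delta_0\le\delta\le1$ and $\|S\|_{L^\infty}\le1/r$, then $V_w(r,\delta)\le C(1+\|S\|_{L^1})\,r$, with $C=C(\delta_0,b,R,\Omega)$.
\end{lem}

\begin{proof}
Let $\sigma=\int_{-2R}^{2R}|m^k|\,dk$. There is $\Lambda$ such that $z$ is $(r,\delta)$-regular whenever the ball of radius $\Lambda r$ about $z$ lies in $\Omega$ and has $\sigma$-measure at most $r^{d-1}/\Lambda$. Otherwise take counterexamples with $\Lambda=j$. By Lemmas \ref{lem:compact} and \ref{lem:DG}, a subsequence of $w_j(z_j+r_j\cdot)$ tends to a constant in $L^\infty_{loc}(\R^d)$, so $z_j$ is regular for large $j$, a contradiction. The estimate follows from Fubini's theorem and Chebyshev's inequality.
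\end{proof}

\subsection*{Passing from one amplitude to the next}
Fix parameters $q_0\in(0,1)$, $\gamma_0\in[0,1)$ and $\Gamma\ge10D^2$. A regular box $B$ of size $(r,\delta)$ is \emph{$M$-good} if
\[
|E_w(\tau r,\lambda\delta)\cap\tfrac14B|\le\Gamma\tau^{q_0}\lambda^{-\gamma_0}|B|
\]
whenever $\tau,\lambda\in[1/M,1]$ are powers of $2$. Let $X_w^M(r,\delta)$ be the measure of the set of centres of regular boxes of size $(r,\delta)$ that are not $M$-good.

\begin{lem}\label{lem:step}
Let $0<q<q_0$, $\gamma>\gamma_0$ and $\theta>0$. There is $M$, independent of $w$, such that for $r>0$ and $\delta\le1/M$,
\[
V_w(r,\delta)\le\theta\sup_{1\le\tau,\lambda\le M}\tau^{-q}\lambda^\gamma V_w(\tau r,\lambda\delta)+M\sup_{1\le\tau,\lambda\le M}X_w^M(\tau r,\lambda\delta).
\]
\end{lem}

\begin{proof}
Denote the first supremum by $\mathcal S$. Let $H\ge2$ be a power of $2$, let $J\ge1$ be an integer, and let $M$ be large in terms of both. For $0\le j<J$, let $Y_j$ consist of the points of $E_w(r,\delta)$ that are $(2^jr,H\delta)$-regular but not $(2^{j+1}r,H\delta)$-regular. Let $Y_J$ consist of those that are $(2^Jr,H\delta)$-regular. Then $E_w(r,\delta)\subset E_w(r,H\delta)\cup\bigcup_jY_j$.

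Apply Lemma \ref{lem:cover}(1) to the $M$-good boxes of size $(2^jr,H\delta)$ centred in $Y_j$. This gives
\[
|Y_j|\le X_w^M(2^jr,H\delta)+C\Gamma2^{-jq_0}H^{\gamma_0}\Big|\bigcup_i B_i\Big|.
\]
For $j<J$ the union lies in $E_w(C_12^jr,H\delta)$, by Lemma \ref{lem:cover}(3). For $j=J$ it lies in $E_w(C_H2^Jr,\delta)$, with $C_H$ depending on $H$ and $D$. Indeed, a regular box of that size centred in $B_i$ would have a level $v'$ within $2H\delta$ of that of $B_i$. By \eqref{eq:doubling} it would contain $z_i+rK(v',\delta)$, although the centre $z_i$ of $B_i$ belongs to $E_w(r,\delta)$.

Apart from the terms $X_w^M$, we have bounded $V_w(r,\delta)$ by
\[
\Big(H^{-\gamma}+C\Gamma H^{\gamma_0-\gamma}\sum_{j\ge0}2^{-j(q_0-q)}+C\Gamma C_HH^{\gamma_0}2^{-J(q_0-q)}\Big)\mathcal S.
\]
Choose first $H$ and then $J$ so that the bracket is at most $\theta$.
\end{proof}

\begin{lem}\label{lem:iterate}
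Let $M$ be given by Lemma \ref{lem:step} with $\theta=1/2$. If $w$ is free and $X_w^M(r,\delta)\le G\,r^q\delta^{-\gamma}$ for all $r,\delta$, then $V_w(r,\delta)\le C(1+G)r^q\delta^{-\gamma}$ for all $r,\delta$, with $C$ independent of $w$.
\end{lem}

\begin{proof}
For $r_0>0$, the supremum $\mathcal Q$ of $r^{-q}\delta^\gamma V_w(r,\delta)$ over $r\ge r_0$ and $\delta\le1$ is finite. Use Lemma \ref{lem:step} for $\delta\le1/M$, and Lemma \ref{lem:large} with $V_w\le|\Omega|$ for the other $\delta$. We get $\mathcal Q\le\mathcal Q/2+C(1+G)$, uniformly in $r_0$.
\end{proof}

Good boxes are found by compactness. A regular box of size $(r,\delta)$ and level $v$ is \emph{$\Lambda$-quiet} if
\[
\Lambda B\subset\Omega\quad\text{and}\quad\int_{v-2\delta}^{v+2\delta}|m^k|(\Lambda B)\,dk\le\frac{\delta^2}{\Lambda r}|B|.
\]

\begin{lem}\label{lem:blowup}
Let $B_j$ be regular boxes of sizes $(r_j,\delta_j)$ for solutions $w_j$, with $r_j\|S_j\|_{L^\infty}/\delta_j\to0$. Suppose that the corresponding curves form a blow-up sequence $b_j\to b_\infty$, and let $K_\infty$ be the set $K(0,1)$ of $b_\infty$. Along a subsequence, the rescalings \eqref{eq:rescale} converge in $L^1_{loc}(K_\infty)$ to a free solution $\tilde w$ for $b_\infty$, with $|\tilde w|\le1$.
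\begin{enumerate}
\item Suppose that for all $\tau>0$ and $\lambda\le1$,
\begin{equation}\label{eq:limit}
|E_{\tilde w}(\tau,\lambda)\cap\tfrac14K_\infty|\le\frac\Gamma{5D}\tau^{q_0}\lambda^{-\gamma_0}|K_\infty|.
\end{equation}
Then, for each $M$, the boxes of the subsequence are eventually $M$-good.
\item If $B_j$ is $\Lambda_j$-quiet with $\Lambda_j\to\infty$, then \eqref{eq:limit} holds.
\end{enumerate}
\end{lem}

\begin{proof}
Convergence follows from \eqref{eq:cacc} and Lemma \ref{lem:compact}. The sets $K_j(v,\lambda)$ of $b_j$ converge to the sets $K_\infty(v,\lambda)$ of $b_\infty$, which inherit the doubling constant $D$ for $|v|,\lambda\le2$.

(1) Let $y$ be $(2D\tau,\lambda/2)$-regular for $\tilde w$, with level $v$. Then $|\tilde w-v|\le\lambda/2$ on $y+2\tau K_\infty(v,\lambda)$. By Lemma \ref{lem:DG}, $|\tilde w_j-v|\le\lambda$ on $y+\tau K_j(v,\lambda)$ for large $j$. So $y$ is eventually $(\tau,\lambda)$-regular for $\tilde w_j$. By Fatou's lemma and \eqref{eq:limit},
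\[
\limsup_j|E_{\tilde w_j}(\tau,\lambda)\cap\tfrac14K_j(0,1)|\le\tfrac45\Gamma\tau^{q_0}\lambda^{-\gamma_0}|K_\infty|.
\]
Only finitely many pairs $(\tau,\lambda)$ enter the definition of $M$-good.

(2) By Lemma \ref{lem:compact} with $I=(-2,2)$, the function $\tilde w$ is constant. The left side of \eqref{eq:limit} then vanishes for $\tau\le1/(2D)$. For larger $\tau$ the right side is at least $|K_\infty|$.
\end{proof}

\subsection*{Free solutions of the Burgers equation}
In this subsection $b=\pi_n=(1,v,\dots,v^n)$, $R=1$ and $Q=Q_n=K(0,1)$. For each $(v,\delta)$ there is a triangular matrix $L$ with
\begin{equation}\label{eq:sym}
L\pi_n=\pi_n(v+\delta\,\cdot),\qquad Le_n=\delta^ne_n.
\end{equation}
We always use this $L$. Then \eqref{eq:rescale} preserves the equation (cf.\ \cite{SS,Si}), and $K_\infty=Q$.

\begin{prop}\label{prop:burgers}
For each $n\ge0$ there is $\gamma(n)\in[0,1)$ such that, for every $q\in(0,1)$, all free solutions on $Q_n$ with $|w|\le1$ satisfy
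\[
V_w(r,\delta)\le C(n,q)\,r^q\delta^{-\gamma(n)}\qquad\forall r>0,\ \delta\le1.
\]
\end{prop}

What matters later is that $\gamma(n)<1$ does not depend on $q$.

\begin{proof}
For $n=0$ free solutions are constant, and $\gamma(0)=0$ works. Let $n\ge1$, assume the result for $n-1$, and fix $\gamma'\in(\gamma(n-1),1)$. Each of the three steps below proves an estimate for every $q\in(0,1)$. In each we choose, in this order, $q_0\in(q,1)$, the parameters $\gamma_0$ and $\Gamma$, the number $M$ of Lemma \ref{lem:iterate}, and a large $\Lambda$.

\smallskip
\emph{Step 1: solutions that are $BV$ in $x_n$.} We claim that free solutions on $\Omega=\frac12Q$ satisfy
\begin{equation}\label{eq:BV}
V_w(r,\delta)\lesssim\big(1+|\partial_{x_n}w|(\Omega)\big)r^q\delta^{-\gamma'}.
\end{equation}
A free solution $\tilde w$ on $Q_n$ that does not depend on $x_n$ comes from a free solution on $Q_{n-1}$. The projection that forgets $x_n$ maps the sets $K(v,\lambda)$ of $\pi_n$ onto those of $\pi_{n-1}$. So for $\tau\le1/(2D^2)$, a point of $\frac14Q_n$ is $(\tau,\lambda)$-regular if its projection is. By induction, $\tilde w$ satisfies \eqref{eq:limit} with $\gamma_0=\gamma(n-1)$ and a large $\Gamma$.

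Consequently there is $\Lambda$ such that every regular box with
\[
r\delta^{n-1}|\partial_{x_n}w|(B)\le|B|/\Lambda
\]
is $M$-good. Indeed, by \eqref{eq:sym} a sequence of counterexamples with $\Lambda\to\infty$ has a limit independent of $x_n$, which contradicts Lemma \ref{lem:blowup}. Lemma \ref{lem:cover}(2) now gives $X_w^M\lesssim r|\partial_{x_n}w|(\Omega)$. Since also $X^M_w\le|\Omega|$, Lemma \ref{lem:iterate} gives \eqref{eq:BV}.

\smallskip
\emph{Step 2: solutions that do not cross their translates.} Two free solutions always satisfy $\dv\Phi(w_1,w_2)\le0$, by Lemma \ref{lem:basic}(3). We say that they \emph{do not cross} if equality holds. Fix $s_0>0$ with $s_0e_n\in\frac14Q$, and put $w^s=w(\cdot+se_n)$. Let $w$ be a free solution on $Q$ such that
\begin{equation}\label{eq:nocross}
\dv\Phi(w,w^s)=0\quad\text{in }\tfrac34Q,\qquad0\le s\le s_0.
\end{equation}
We claim that its restriction to $\frac14Q$ satisfies
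\begin{equation}\label{eq:step2}
V_w(r,\delta)\lesssim r^q\delta^{-\gamma'}.
\end{equation}

\emph{(a) Sorting.} Let $w_1,w_2$ be free solutions that do not cross. Then $\dv F(w_1\vee w_2)=0$, and Lemma \ref{lem:basic}(3) shows that $w_1\vee w_2$ is a free solution. So is $w_1\wedge w_2$, by symmetry, and these two do not cross. For a third free solution $w_3$,
\[
\Phi(w_1\vee w_2,w_3)+\Phi(w_1\wedge w_2,w_3)=\Phi(w_1,w_3)+\Phi(w_2,w_3).
\]
Both terms on the left have non-positive divergence. So if $w_3$ crosses neither $w_1$ nor $w_2$, it crosses neither their maximum nor their minimum. By repeating this exchange, a finite family of pairwise non-crossing free solutions is sorted into an increasing family of free solutions.

On $\frac12Q$ the translates $w^s$, $0\le s\le s_0$, are pairwise non-crossing. Let $\theta\mapsto U_\theta(z)$, $0<\theta<1$, be the non-decreasing function with the same distribution as $s\mapsto w^s(z)$, that is,
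\[
|\{\theta:U_\theta(z)>v\}|=\chi(z,v):=\frac1{s_0}\int_0^{s_0}\one_{w^s(z)>v}\,ds.
\]
The $L^1_\theta$ distance between two non-decreasing functions equals the $L^1_v$ distance between their distribution functions. The Riemann sums for $\chi$ converge in $L^1_{z,v}$, so the sorted finite families converge to $U$ in $L^1_{z,\theta}$. Hence $U_\theta$ is a free solution on $\frac12Q$ for a.e.\ $\theta$. Since $|\partial_{x_n}\chi|\le1/s_0$, the same identity gives $\int_0^1|\partial_{x_n}U_\theta|(\frac12Q)\,d\theta\lesssim1$. By Step 1,
\begin{equation}\label{eq:VU}
\int_0^1V_{U_\theta}(\rho,\delta)\,d\theta\lesssim\rho^q\delta^{-\gamma'}\qquad\forall\rho>0.
\end{equation}

Let $m^k_\theta$ be the dissipation of $U_\theta$, and $G_\theta$ its set of $(\rho,\delta)$-regular points. In a regular box $B$ of size $(2^j\rho,\delta)$, the measure $m_\theta^k$ vanishes unless $k$ is within $\delta$ of the level. So \eqref{eq:cacc} gives $\int m_\theta^k(\frac14B)\,dk\lesssim\delta^2|B|/(2^j\rho)$. Apply Lemma \ref{lem:cover}(1),(3) to the points that are $(2^j\rho,\delta)$-regular but not $(2^{j+1}\rho,\delta)$-regular, and sum over $j\ge0$. With \eqref{eq:VU} we obtain
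\begin{equation}\label{eq:mU}
\frac\rho{\delta^2}\int_0^1\!\!\int m^k_\theta(G_\theta)\,dk\,d\theta\lesssim\sum_{j\ge0}2^{-j}(2^j\rho)^q\delta^{-\gamma'}\lesssim\rho^q\delta^{-\gamma'}.
\end{equation}

\emph{(b) A concave functional.} Take $\gamma_0=0$ and $\Gamma=10D^2$. By Lemma \ref{lem:blowup} there is $\Lambda\ge1$ such that all $\Lambda$-quiet boxes of free solutions are $M$-good. By Lemma \ref{lem:iterate}, it suffices to show that $X^M_w(r,\delta)\lesssim r^q\delta^{-\gamma'}$ on $\frac14Q$. We may assume that $r$ is small. Put $\rho=D\Lambda r$ and, for $|v|\le3$,
\begin{gather*}
P=z+\rho K(v,\delta),\qquad I=[v-3\delta,v+3\delta],\\
\Psi_w(z,v)=\frac1{|P|}\min\Big\{|P\cap\{w\in I\}|,\ \frac\rho{\delta^2}\int_Im^k(P)\,dk\Big\}.
\end{gather*}
Let $B$ be a regular box of size $(r,\delta)$, centre $z$ and level $v_0$, with $\Lambda B\subset\frac14Q$, that is not $\Lambda$-quiet. For $|v-v_0|\le\delta$ we have $\Lambda B\subset P$ and $|P|\lesssim|B|$, so $\Psi_w(z,v)\gtrsim1$. Therefore
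\[
X^M_w(r,\delta)\lesssim r+\frac1\delta\int_{-3}^3\int_{\frac14Q}\Psi_w\,dz\,dv.
\]
The set $Q'=\frac14Q-[0,s_0]e_n$ is relatively compact in $\frac12Q$, so $2P\subset\frac12Q$ for $z\in Q'$. For every $s\in[0,s_0]$ we have $\int_{\frac14Q}\Psi_w\,dz\le\int_{Q'}\Psi_{w^s}\,dz$. Now average in $s$. The average of a minimum is at most the minimum of the averages. Also, any function of $w^s(z)$ has the same average in $s$ as that function of $U_\theta(z)$ has in $\theta$; this applies in particular to $F(\cdot\vee k)$. Hence
\begin{equation}\label{eq:XPsi}
X^M_w(r,\delta)\lesssim r+\frac1\delta\int_{-3}^3\int_{Q'}\bar\Psi\,dz\,dv,
\end{equation}
where
\[
|P|\,\bar\Psi=\min\Big\{\int_0^1|P\cap\{U_\theta\in I\}|\,d\theta,\ \frac\rho{\delta^2}\int_0^1\!\!\int_Im^k_\theta(P)\,dk\,d\theta\Big\}.
\]

\emph{(c) Using the order.} Put $C_2=4D^3+1$,
\[
E_\theta=E_{U_\theta}(C_2\rho,\delta),\qquad N_\theta=2P\cap\{|U_\theta-v|\le5\delta\}.
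\]
We claim that for every $(z,v)\in Q'\times[-3,3]$,
\begin{equation}\label{eq:order}
|P|\,\bar\Psi\lesssim\int_0^1\Big(|N_\theta\cap E_\theta|+\frac\rho{\delta^2}\int_Im_\theta^k(P\cap G_\theta)\,dk\Big)d\theta.
\end{equation}
Observe first what happens if $N_\theta\setminus E_\theta$ contains a Lebesgue point $y$ of $U_\theta$. The regular box at $y$ has a level $v'$ with $|v'-v|\le6\delta$, so by \eqref{eq:doubling} it contains $2P+\rho K(v',\delta)$. Consequently
\begin{equation}\label{eq:obs}
|U_\theta-U_\theta(y)|\le2\delta\ \text{ a.e.\ on }2P,\qquad P\subset G_\theta.
\end{equation}

If for a.e.\ $\theta$ the set $P\cap\{U_\theta\in I\}$ lies in $E_\theta$ up to a null set, the first entry of the minimum gives \eqref{eq:order}. Otherwise \eqref{eq:obs} provides $\theta_0$ with $|U_{\theta_0}-v|\le5\delta$ on $2P$. Since the family is ordered, on $2P$ we have $U_\theta\le v+5\delta$ for $\theta\le\theta_0$ and $U_\theta\ge v-5\delta$ for $\theta\ge\theta_0$. Take $\varphi$ supported in $2P$, equal to $1$ on $P$, with $|b(k)\cdot\nabla\varphi|\lesssim1/\rho$ for $|k-v|\le5\delta$. One of the two forms of \eqref{eq:cacc} then gives, for a.e.\ $\theta$,
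\[
\frac\rho{\delta^2}\int_Im^k_\theta(P)\,dk\lesssim|N_\theta|.
\]
We use this bound for those $\theta$ with $|N_\theta\setminus E_\theta|=0$. For the others, $P\subset G_\theta$ by \eqref{eq:obs}. So the second entry of the minimum gives \eqref{eq:order}.

Insert \eqref{eq:order} in \eqref{eq:XPsi}. Fubini's theorem, \eqref{eq:VU} and \eqref{eq:mU} yield
\[
X^M_w(r,\delta)\lesssim r+\int_0^1\Big(|E_\theta|+\frac\rho{\delta^2}\int m^k_\theta(G_\theta)\,dk\Big)d\theta\lesssim r^q\delta^{-\gamma'}.
\]
This proves \eqref{eq:step2}.

\smallskip
\emph{Step 3: general solutions.} The curve $\pi_n$ satisfies \eqref{H1} with $\alpha=1/n$. The averaging lemma of \cite{LPT}, applied to \eqref{eq:kin} after a cut-off, therefore gives $\kappa>0$ with the following property. Free solutions with $|w|\le1$ on $\{|z|<2\}$ satisfy $\int_{|z|<1}|\Delta_hw|\le C(n)|h|^\kappa$ for $|h|\le1/2$.

Let $w$ be a free solution on $Q$. On $Q^r=\{z\in Q:\dist(z,\partial Q)>4r\}$ consider the measure
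\[
\sigma=-\int_0^{s_0}\dv\Phi\big(w,w(\cdot+sr\delta^ne_n)\big)\,ds\ge0.
\]
Test with a cut-off equal to $1$ on $Q^r$ whose gradient is at most $1/r$ and is supported in $\{3r\le\dist(z,\partial Q)\le4r\}$. This layer is covered by $\lesssim r^{1-d}$ balls of radius $r$, and on each the increment of $w$ has integral $\lesssim r^d\delta^{n\kappa}$. Hence $\sigma(Q^r)\lesssim\delta^{n\kappa}$.

By Step 2, solutions with \eqref{eq:nocross} satisfy \eqref{eq:limit} with $\gamma_0=\gamma'$ and a large $\Gamma$. So there is $\Lambda$ such that every regular box $B\subset Q^r$ of size $(r,\delta)$ with $\sigma(B)\le\delta|B|/(\Lambda r)$ is $M$-good. Indeed, by \eqref{eq:sym} a limit of counterexamples satisfies $\int_0^{s_0}\dv\Phi(\tilde w,\tilde w^s)\,ds=0$ in $\frac34Q$. The integrand is non-positive and continuous in $s$ as a distribution. Thus \eqref{eq:nocross} holds, and Lemma \ref{lem:blowup} gives a contradiction.

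By Lemma \ref{lem:cover}(2), $X^M_w(r,\delta)\lesssim r+r\delta^{n\kappa-1}$. Lemma \ref{lem:iterate} completes the induction, with any $\gamma(n)<1$ larger than $\gamma'$ and $1-n\kappa$.
\end{proof}

\subsection*{Truncating the force}
We return to a general flux. Put $\Sigma=(-\infty,T)\times\R^n$.

\begin{lem}\label{lem:penal}
Let $u\in L^1(\Sigma)$ vanish for $t<0$, satisfy $|u|\le R$ and have a finite defect $\mu$. Let $\beta(t,s)$ be measurable in $t$ and uniformly Lipschitz in $s$, with $s\beta(t,s)\ge0$. There is a unique bounded solution $w\in C((-\infty,T];L^1(\R^n))$ that vanishes for $t\le0$ and has the force $S=\beta(t,u-w)$. It satisfies
\[
|w|\le R,\qquad\|S\|_{L^1(\Sigma)}\le\mu(\Sigma).
\]
\end{lem}

\begin{proof}
Since $S\le0$ where $w\ge R$, any such solution has $\dv F(w\vee R)\le0$, so $w\le R$. Likewise $w\ge-R$. We may therefore assume that $\beta$ is bounded. Existence and uniqueness then follow by Picard iteration from the well-posedness of \eqref{eq:scl}, in the form $\|w^1(t)-w^2(t)\|_{L^1}\lesssim\|S^1-S^2\|_{L^1((0,t)\times\R^n)}$ for equal initial data; see \cite{Kr} and \cite[Appendix A]{GL}.

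Now double the variables as in \cite{Kr}. Add the inequality for $u(z)$ with $k=w(z')$ to the inequality for $w(z')$ with $k=u(z)$, and test with $\varphi(z)\eta_\e(z-z')$, where $\eta_\e$ is a mollifier. The force vanishes where $u=w$. Hence, at common Lebesgue points, the averages in $z$ of $\sgn(w(z')-u(z))S(z')$ tend to $-|S(z')|$. We obtain
\[
\dv\Phi(u,w)+|S|\le\mu.
\]
The time component of $\Phi(u,w)$ is $|u-w|\ge0$, and it vanishes for $t<0$. Integrating over $\Sigma$ gives the claim.
\end{proof}

With $\beta(s)=G\,((s/\e)\wedge1)\vee(-G)$ we obtain, for any $G,\e>0$, a solution $w$ with
\begin{equation}\label{eq:CZ}
\|S\|_{L^\infty}\le G,\qquad\|S\|_{L^1}\le\mu(\Sigma),\qquad|\{|u-w|>\e\}|\le\frac{\mu(\Sigma)}G.
\end{equation}
This plays the role of the Calder\'on--Zygmund decomposition at height $G$. The constant in the second inequality is exactly $1$, which lets us stay within a fixed class of solutions.

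\subsection*{Proofs of Theorem \ref{thm:level} and Theorem \ref{thm:scl}}

\begin{proof}[Proof of Theorem \ref{thm:level}]
The statement is local, and trivial unless $h$ is small. By Lemma \ref{lem:basic}(1) and a translation, we may assume that $u$ is as in Lemma \ref{lem:penal} and replace $\mathcal K$ by a ball $\Omega\subset\Sigma$. We may also assume that $q>\gamma(N)$.

Let $\mathcal A$ be the class of integrable solutions on $\Sigma$ that vanish for $t<0$ and satisfy $|w|\le R$ and $\|S\|_{L^1}\le\mu(\Sigma)$. Regular boxes always refer to the restriction to $\Omega$. For $r_0>0$ let
\[
\mathcal Q=\sup\Big\{\Big(\frac\delta r\Big)^qV_w(r,\delta):\ r\ge r_0,\ \delta\le1,\ w\in\mathcal A,\ \|S\|_{L^\infty}\le\frac\delta r\Big\}.
\]
This is finite, and we shall bound it independently of $r_0$.

\smallskip
\emph{Step 1: boxes that are not good.} Fix $q_0\in(q,1)$ and $\gamma_0=\gamma(N)$. If $\Gamma$ is large, then \eqref{eq:limit} holds for all free solutions with $|\tilde w|\le1$ and all non-degenerate polynomial curves $b_\infty=\Pi\pi_N$. To see this, make a linear change of variables so that $\Pi$ has orthonormal rows. Then $\tilde w\circ\Pi$ is a free Burgers solution on $Q_N$, and $\Pi$ maps its regular boxes onto regular boxes of $\tilde w$. Over each point of $\frac14K_\infty=\Pi(\frac14Q_N)$, the fibre of $Q_N$ contains a translate of $\frac34Q_N\cap\ker\Pi$. So \eqref{eq:limit} follows from Proposition \ref{prop:burgers} and Fubini's theorem.

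Put $C_3=2D^2$. Let $M$ be given by Lemma \ref{lem:step} with $\gamma=q$ and $\theta=1/(8C_3)$. By (H2) and Lemma \ref{lem:blowup} there is $\Lambda$ with the following property. If
\begin{equation}\label{eq:small}
\delta\le\frac1\Lambda,\qquad\|S\|_{L^\infty}\le\frac\delta{\Lambda r},
\end{equation}
then a regular box of size $(r,\delta)$ and level $v$ is $M$-good whenever $\dist(v,Z)\ge\Lambda\delta$, and also whenever it is $\Lambda$-quiet.

Consider any other regular box $B$ of this size with $\Lambda B\subset\Omega$, and let $z$ be its centre. Its level is within $\Lambda\delta$ of one of finitely many points $v_0\in Z$. By \eqref{eq:doubling}, $\Lambda B\subset z+P_0$, where $P_0=C_\Lambda rK(v_0,\delta)$ and $|P_0|\lesssim|B|$. The measure
\[
\sigma=\frac1\delta\int_{|k-v_0|\le(\Lambda+2)\delta}|m^k|\,dk
\]
on $\Omega$ has bounded mass by \eqref{eq:cacc}; this is the counterpart of the singular moment bound of \cite{GL}. Since $B$ is not quiet, $\sigma(z+P_0)\gtrsim\delta|P_0|/r$. By Chebyshev's inequality,
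\begin{equation}\label{eq:Xforce}
X^M_w(r,\delta)\lesssim r/\delta\qquad\text{for }w\in\mathcal A\text{ satisfying \eqref{eq:small}.}
\end{equation}

\smallskip
\emph{Step 2: lowering the force.} Fix $H$ with $(C_3/H)^q\le1/4$, and put $\delta_0=1/(HM\Lambda)$. Let $(r,\delta,w)$ be as in the definition of $\mathcal Q$, with $\delta\le\delta_0$. Apply \eqref{eq:CZ} to $w$, which has defect $|S|$, with $G=\delta/(2C_3M\Lambda r)$ and $\e=\delta/4$. We obtain $w'\in\mathcal A$ such that
\[
Y=\{|w-w'|>\delta/4\}\quad\text{satisfies}\quad|Y|\lesssim r/\delta.
\]
For $1\le\tau,\lambda\le M$, the solution $w'$ satisfies \eqref{eq:small} at the size $(\tau C_3r,\lambda\delta/2)$. In particular it is admissible in $\mathcal Q$ at that size. Lemma \ref{lem:step} and \eqref{eq:Xforce} give
\begin{equation}\label{eq:wprime}
V_{w'}(C_3r,\delta/2)\le\tfrac14\mathcal Q\,(r/\delta)^q+Cr/\delta.
\end{equation}

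\smallskip
\emph{Step 3: returning to $w$.} We claim that
\begin{equation}\label{eq:transfer}
V_w(r,\delta)\le V_w(C_3r,H\delta)+V_{w'}(C_3r,\delta/2)+C|Y|.
\end{equation}
Let $z\in E_w(r,\delta)\setminus Y$ be a Lebesgue point of $w$ and $w'$. Suppose that it is the centre of a regular box for $w$ of size $(C_3r,H\delta)$, and of a regular box $B'$ for $w'$ of size $(C_3r,\delta/2)$ and level $v$. The two levels differ by at most $2H\delta$. So both boxes contain $P=z+2rK(v,\delta)$, and
\[
|w-v|\le3H\delta\ \text{ on }P,\qquad|w-v|\le\tfrac34\delta\ \text{ on }P\setminus Y.
\]
It follows that $|Y\cap P|\ge c|P|$ with $c=c(b,R,H)>0$. Otherwise, rescale a sequence of counterexamples by \eqref{eq:rescale}. The functions $\tilde w_j$ are bounded by $3H$, their forces are bounded by $1$, and $(|\tilde w_j|-\frac34)_+\to0$ in $L^1_{loc}(2K_\infty)$. By Lemma \ref{lem:DG}, $|\tilde w_j|\le1$ on $K_j(0,1)$ for large $j$. This says that $z_j$ is $(r_j,\delta_j)$-regular, a contradiction. As $|P|\sim|B'|$, Lemma \ref{lem:cover}(2) for $w'$, with $\sigma=\one_Y\,dz$, proves \eqref{eq:transfer}.

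Since $H\ge C_3$, the triple $(C_3r,H\delta,w)$ is admissible in $\mathcal Q$, so $V_w(C_3r,H\delta)\le\frac14\mathcal Q(r/\delta)^q$. With \eqref{eq:wprime}, \eqref{eq:transfer} and $V_w\le|\Omega|$ we find
\[
V_w(r,\delta)\le(\mathcal Q/2+C)(r/\delta)^q.
\]
For $\delta>\delta_0$ this holds by Lemma \ref{lem:large}. Hence $\mathcal Q\le2C$ for every $r_0$.

\smallskip
\emph{Step 4: conclusion.} We may assume $\lambda\le2R$ and $h\neq0$. Put $\delta=\lambda/(4R)$ and $r=C|h|\delta^{-1/\alpha}$, so that $h\in rK(v,\delta)$ for every level $v$, by \eqref{eq:ball}. Let $w$ be given by \eqref{eq:CZ} with $G=\delta/r$ and $\e=\delta$. At almost every $(r,\delta)$-regular point $z$ we have $|\Delta_hw(z)|\le2\delta$. Then $|\Delta_hu(z)|\le4\delta\le\lambda$, unless $z$ or $z+h$ lies in $\{|u-w|>\delta\}$. The set in \eqref{eq:level} thus has measure $\lesssim\min\{1,(r/\delta)^q+r/\delta\}$. Since $r/\delta\sim|h|/\lambda^{p_*}$, the proof is complete.
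\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scl}]
For large $R$, the average $\bar f$ is a Lipschitz function of $u_R=(u\wedge R)\vee(-R)$. By Lemma \ref{lem:basic}(2) we can choose $R$ so that $u_R$ has a defect. Hence $\bar f$ satisfies \eqref{eq:level}, and
\[
\int_{\mathcal K}|\Delta_h\bar f|^p\,dz\lesssim\int_0^{2\|\bar f\|_\infty}\lambda^{p-1}\min\Big\{1,\Big(\frac{|h|}{\lambda^{p_*}}\Big)^q\Big\}d\lambda.
\]
If $p<p_*$, take $q>p/p_*$; the integral is $\lesssim|h|^{p/p_*}$. If $p\ge p_*$, it is $\lesssim|h|^q$ for every $q<1$.
\end{proof}

\section{Optimality}\label{s:sharp}

\subsection*{From defects to forces}
It is enough to construct functions with bounded defect.

\begin{lem}\label{lem:glue}
Let $w_j$ be uniformly bounded functions on a cube $W\subset\R^d$, with defects of uniformly bounded mass. Let $h_j\to0$ and $1\le p<\infty$. There are $c>0$, a compact set $\mathcal K\subset(0,T)\times\R^n$ and a bounded entropy solution $u$ of \eqref{eq:scl}, with $u_0=0$ and $S\in L^1$, such that for all large $j$,
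\[
\int_{\mathcal K}|\Delta_{cj^{-2}h_j}u|^p\gtrsim j^{-2d}\int_{W\cap(W-h_j)}|\Delta_{h_j}w_j|^p.
\]
\end{lem}

\begin{proof}
Extend $w_j$ by zero and shrink its support by the factor $cj^{-2}$. Translate the results into a fixed compact set and into disjoint slabs $\{t_j<t<t_{j+1}\}$, with $0<t_j\uparrow t_*<T$. By Lemma \ref{lem:basic}(1), their sum $w$ has a defect of mass $\lesssim\sum j^{-2n}$. Apply Lemma \ref{lem:penal} to $w$ up to each time $t_j$, with $\beta(t,s)=k_is$ on the $i$-th slab. This defines a bounded solution $u$ for $t<t_*$, with
\[
\|S\|_{L^1}=\sum_jk_j\|u-w\|_{L^1(\{t_j<t<t_{j+1}\})}\le C,
\]
whatever the numbers $k_j>0$. Continue it with $S=0$ for $t\ge t_*$, and let $k_j$ grow fast enough.
\end{proof}

Consider a piecewise constant function with a polyhedral jump set. Take a face with states $v_-<v_+$ and unit normal $\xi$ pointing towards $v_+$, and define its \emph{profile} $m(k)=\xi\cdot(F(k)-F(v_-))$. On this face $\dv\Phi(w,k)$ has density $m(v_+)-2m(k)$ for $k\in[v_-,v_+]$, and the density is locally constant in $k$ outside that interval. The face therefore contributes at most $3\max|m|$ per unit area to the defect. It contributes nothing if it is \emph{admissible}, meaning that $m\ge0$ on $[v_-,v_+]$ and $m(v_+)=0$.

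\subsection*{Proof of Theorem \ref{thm:sharp}}

\begin{proof}[Proof of (1)]
Let $\delta=2^{-j}$. Let $w_j$ alternate between $v_0$ and $v_0+\delta$ on slabs of width $\delta^{p_*}$ orthogonal to $\xi$. The profiles are $O(\delta^{p_*})$, so the defect is bounded. For $h_j=\delta^{p_*}\xi$ we have $|\Delta_{h_j}w_j|=|h_j|^{1/p_*}$ a.e. Apply Lemma \ref{lem:glue} with $p=1$.
\end{proof}

\begin{rem}\label{rem:rough}
Let $n=1$, $\ell>2$ and $0<k<\ell-1$. Put $a(v)=|v|^\ell\cos(|v|^{-k})$ near $0$, and extend $a$ smoothly so that $a'$ and $a''$ have no common zero $v\ne0$. Then $a\in C^\beta$ for $\beta<\ell/(k+1)$. On a period of the cosine located at a small $v_1$, the function $a/|v_1|^\ell$ is $C^2$-close to the cosine in the variable $|v|^{-k}$. So a set $\{|a-c|\le\delta\}$ fills a fraction $\lesssim(\delta/|v_1|^\ell)^{1/2}$ of that period. Summing over the periods with $|v_1|>\delta^{1/\ell}$ gives \eqref{H1} with $\alpha=1/\ell$. However, integration by parts gives $A(v)-A(0)=O(|v|^{\ell+k+1})$. The proof of (1), with slabs of width $\delta^{\ell+k+1}$, then excludes every $s>1/(\ell+k+1)$.
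\end{rem}

\begin{proof}[Proof of (2)]
Put $y=\xi\cdot z$. Since $g(0)=0$, the variables $t$ and $y$ are independent. For $w=v_0+\omega(t,y)$ the free equation reads $\partial_t\omega+\partial_yG(\omega)=0$, where $G(v)=\int_0^vg$ is convex for small $v>0$. Let $H(\delta)=\delta g(\delta)-G(\delta)\sim\delta^{p_*}$. For $C\e^2<t<\e$, with $C$ large and fixed, define $\delta(t)$ by $tH(\delta(t))=\e^2$. Consider the $N$-wave
\[
\omega(t,y)=g^{-1}(y/t)\quad\text{for }0<y<tg(\delta(t)),\qquad\omega=0\quad\text{otherwise}.
\]
Its shock has speed $G(\delta)/\delta$ and is admissible. Its mass is $\e^2$, and its width is $\gtrsim\e^2$ and at most $\e/2$. Set $\omega=0$ at all other times, and repeat this pattern with period $\e$ in $t$ and $y$.

Creating and removing one wave costs $O(\e^2)$, so the defect in $W$ is bounded. Let $h$ have zero time component, with $\xi\cdot h=c\e^2\sim|h|$ for a small $c$. On a strip of width $c\e^2$ behind each shock we have $|\Delta_hw|\gtrsim\delta(t)$. Hence
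\[
\int_{W\cap(W-h)}|\Delta_hw|^{p_*}\gtrsim\e^{-2}\int_{C\e^2}^\e|h|\,\frac{\e^2}t\,dt\sim|h|\log\frac1\e.
\]
Take $\e=\exp(-2^j)$ and apply Lemma \ref{lem:glue}.
\end{proof}

\begin{proof}[Proof of (3)]
We break a shock into many smaller ones, at a small cost in defect, and iterate. For a polynomial $m$ of degree at most $n+1$, define $\xi(m)\in\R^d$ by $\xi(m)\cdot\pi_n=m'$. The \emph{strength} of an admissible face is its profile multiplied by its area.

Let $P(v)=(1-v^2)^2$. Then $w_*=\sgn(\xi(P)\cdot z)$ is an admissible shock. Let $W$ be a cube bisected by this shock, parallel to two of its sides, in which the shock has strength $P$. A \emph{copy} is the image of $(W,w_*)$ under $z\mapsto z_0+rLz$, $w\mapsto v+\delta w$, with $L$ as in \eqref{eq:sym}. Its \emph{weight} is $\omega=r^{d-1}\delta\det L$, and its strength is $\omega P((\cdot-v)/\delta)$. This map multiplies the mass of a defect by $\omega$. It also multiplies $h^{-1}\int|\Delta_{he_n}w|^{n+1}$ by $\omega$, if $h$ is replaced by $r\delta^nh$.

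We use two operations. Each acts in a cube of side $s$, centred at the origin, that is bisected by an admissible face of strength $m$. Let $\e>0$ be small.

\emph{Corrugation.} Let $m=m_1+m_2$, where $m_1,m_2$ are linearly independent, of degree at most $n+1$, and non-negative on $[v_-,v_+]$. Put $\lambda=(\e s|\xi(m)|)^{-1}$. In the cube, set $w=v_+$ where
\[
\lfloor\lambda\,\xi(m_1)\cdot z\rfloor+\lfloor\lambda\,\xi(m_2)\cdot z\rfloor\ge0,
\]
and $w=v_-$ elsewhere. The new faces are admissible and form two parallel families. By the divergence theorem, their total strengths are $(1+O(\e))m_1$ and $(1+O(\e))m_2$.

\emph{Splitting.} Suppose that $m$ has zeros inside $(v_-,v_+)$. Insert layers of thickness $\e s$ in which $w$ equals these zeros, in increasing order. The new faces are admissible. Their strengths are the restrictions of $m$ to the intervals between consecutive zeros.

Both operations change $w$ only within distance $O(\e s)$ of the face. The inadmissible faces that they create lie on the boundary of the cube and have area $O(\e s^{d-1})$. All but a fraction $O(\e)$ of the new admissible faces can be covered by bisected cubes of side $\e^2s$, with disjoint closures, that meet no other face. The same holds with copies of scale $r=\e^2s$, if the profile is a multiple of a rescaled $P$. We use only finitely many polynomials up to scalar factors, so all constants depend on $n$ alone.

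Let $\mathsf T(v)=\cos(24\arccos v)$ be the Chebyshev polynomial of degree $24$. Then $\deg(P\mathsf T^2)=52\le n+1$. The zeros of $\mathsf T$ in $[-\frac12,\frac12]$ bound seven intervals $I_i=[v_i-\delta_i,v_i+\delta_i]$. There we have $P\ge\frac9{16}$ and $1\le|\arccos'|\le2/\sqrt3$. Since $\sin\pi s\ge\pi s(1-s)$ on $[0,1]$, it follows that
\[
P\mathsf T^2\ge\frac9{16}\Big(\frac{3\pi}{16}\Big)^2P_i\ge\frac16P_i\quad\text{on }I_i,\qquad P_i=P\Big(\frac{\cdot-v_i}{\delta_i}\Big).
\]
Now modify $w_*$ in $W$ in three stages.
\begin{itemize}
\item Corrugate according to $P=P\mathsf T^2+P(1-\mathsf T^2)$.
\item Split the faces of the first family at the zeros of $\mathsf T$.
\item Corrugate the faces belonging to $I_i$ according to $P\mathsf T^2=\frac16P_i+(P\mathsf T^2-\frac16P_i)$.
\end{itemize}
The result takes values in $[-1,1]$ and has a defect of mass $O(\e)$, including the contribution of $\partial W$. It contains disjoint copies of scale $r\sim\e^6$ and total weight $\Theta=\frac76+O(\e)\in[\frac98,2]$.

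Repeat this modification in every copy, for $j$ generations, with $\e=2^{-j}$. In the copies of the last generation, corrugate once more according to
\[
P=\tfrac12P\,(1+v^{n-3})+\tfrac12P\,(1-v^{n-3}).
\]
The resulting function $w_j$ has a defect of mass $\lesssim\e\sum_{i\le j}\Theta^i\lesssim1$. The last two polynomials have degree $n+1$, so their faces are transversal to $e_n$. In the coordinates of a last-generation copy we therefore have $h^{-1}\int|\Delta_{he_n}w|^{n+1}\gtrsim1$ for $0<h\le c\e$. All these copies satisfy $r\delta^n\ge e^{-Cj^2}$. For $h_j=e^{-C'j^2}e_n$ with $C'$ large, summing over the copies gives
\[
\int_{W\cap(W-h_j)}|\Delta_{h_j}w_j|^{n+1}\gtrsim\Theta^j|h_j|\ge(9/8)^j|h_j|.
\]
Since $j\sim\sqrt{\log(1/|h_j|)}$, Lemma \ref{lem:glue} gives the claim.
\end{proof}

\appendix

\section{Entropy inequalities with a defect}\label{a:defect}

\begin{lem}\label{lem:basic}\leavevmode
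\begin{enumerate}
\item Let $u$ have a finite defect $\mu$ in a ball or cube $O$. Then its extension by zero has defect $\mu+C\mathcal H^{d-1}|_{\partial O}$, where $C$ depends on $b$ and $\|u\|_{L^\infty}$.
\item If $u$ is a kinetic solution of \eqref{eq:scl}, then $u_R=(u\wedge R)\vee(-R)$ has a finite defect for a.e.\ $R>0$.
\item If $w_1,w_2$ are free solutions, then $\dv F(w_1\vee w_2\vee k)\le0$ for all $k$. In particular $\dv\Phi(w_1,w_2)\le0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\Phi(u\one_O,k)=\Phi(0,k)+\one_O[\Phi(u,k)-\Phi(0,k)]$, and the bracket is bounded uniformly in $k$. Approximate $\one_O$ from inside by Lipschitz cut-offs.

(2) By the definition in \cite[Appendix A]{GL}, $b(v)\cdot\nabla\one_{u>v}=\partial_v\nu^v+\delta_{v=u}S$, where $\nu^v$ is a finite non-negative measure for a.e.\ $v$. For $|k|<R$,
\[
\Phi(u_R,k)=\int_k^Rb(v)\one_{u>v}\,dv+\int_{-R}^kb(v)(1-\one_{u>v})\,dv.
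\]
So for a.e.\ $R$ and a.e.\ such $k$, we have $\dv\Phi(u_R,k)\le\nu^R+\nu^{-R}+|S|$. This extends to $|k|\le R$ by continuity. For $\pm k>R$ the divergence is the same as for $k=\pm R$.

(3) The field $F(w_1(z)\vee w_2(z')\vee k)$ has non-positive divergence in $z$ and in $z'$, by \eqref{eq:kin}. As in \cite{Kr}, test the sum with $\varphi(z)\eta_\e(z-z')$ and let $\e\to0$. For the last assertion take $k$ below $w_1$ and $w_2$.
\end{proof}

\section{Two compactness lemmas}\label{a:compact}

Here $b_j\to b_\infty$ is a blow-up sequence, $O\subset\R^d$ is open, and $w_j$ is a solution for $b_j$ with force $S_j$. Every compact subset of $O$ lies in the domain of $w_j$ for large $j$.

The first lemma combines the limiting case of velocity averaging \cite{PS} with a Liouville theorem of the kind found in \cite{DOW}. The chain of characteristic segments in its proof appears in \cite{Ma}.

\begin{lem}\label{lem:compact}
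Let $I$ be a bounded open interval, and suppose that the measures $\int_I|m_j^k|\,dk$ are locally uniformly bounded. Then the truncations of $w_j$ to $\bar I$ are precompact in $L^1_{loc}(O)$. If $O=\R^d$ and these measures tend to zero locally, then every limit is constant.
\end{lem}

\begin{proof}
Pass to a subsequence with $\one_{w_j>v}\rightharpoonup\chi$, and put $g_j=\zeta(z)(\one_{w_j>v}-\chi)$ with $\zeta\in C_c^\infty(O)$. Let $\psi\in C^1_c(I)$. By \eqref{eq:kin}, $\dv\int\psi b_j\one_{w_j>v}\,dv$ is locally bounded both as a measure and in $W^{-1,\infty}$. It is therefore precompact in $H^{-1}_{loc}$. It follows that $\dv\int\psi b_\infty g_j\,dv\to0$ in $H^{-1}$.

The $g_j$ are weakly null and have a fixed compact support in $z$, so their $v$-averages also tend to zero in $L^2$ on bounded sets of frequencies. With $\omega=\xi/|\xi|$ we obtain
\[
\int_I\psi\,(b_\infty\cdot\omega)\,\hat g_j(\xi,v)\,dv\to0\quad\text{in }L^2_\xi.
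\]
By density this holds for all $\psi\in C(S^{d-1};L^2(I))$. Take
\[
\psi=\frac{b_\infty\cdot\omega}{|b_\infty\cdot\omega|^2+\e}.
\]
By non-degeneracy and Dini's theorem, $\psi\,b_\infty\cdot\omega\to1$ in $L^2(I)$ as $\e\to0$, uniformly in $\omega$. Hence $\int_Ig_j\,dv\to0$ in $L^2$, which is the first claim.

In the second case a limit $w$ satisfies $b_\infty(v)\cdot\nabla\one_{w>v}=0$ for a.e.\ $v\in I$. Given $k<k'$ in $I$, choose such values $k'>v_1>\dots>v_d>k$ for which the $b_\infty(v_i)$ form a basis. Translating along these vectors in turn gives $\{w>k'\}+h\subset\{w>k\}$ up to a null set, for every $h$. So one of the sets $\{w>k'\}$ and $\{w\le k\}$ is null, and $w$ is constant.
\end{proof}

The second lemma is a version of Silvestre's De Giorgi estimate \cite{Si}. We prove it with the tensor used in \cite{SS} and with Serre's inequality \cite{Se}: if $\mathbf A$ is a bounded, compactly supported field of symmetric positive semi-definite matrices on $\R^d$, $d\ge2$, whose row-wise divergence is a finite measure, then
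\begin{equation}\label{eq:serre}
\int(\det\mathbf A)^{\frac1{d-1}}dz\le c_d\,\|\dv\mathbf A\|_{\mathcal M}^{\frac d{d-1}}.
\end{equation}

\begin{lem}\label{lem:DG}
Let $w_j$ and $S_j$ be uniformly bounded and let $k\in\R$. If $(w_j-k)_+\to0$ in $L^1_{loc}(O)$, then $(w_j-k)_+\to0$ in $L^\infty_{loc}(O)$. The same holds for $(k-w_j)_+$.
\end{lem}

\begin{proof}
By symmetry we treat only $(w_j-k)_+$. The curves $b_j$ inherit \eqref{eq:rev} on bounded sets, and $\sup_{[-1,1]}|b_j\cdot\xi|\gtrsim|\xi|$ for large $j$. Iterating \eqref{eq:rev} gives $\det\int_Jb_j\otimes b_j\,dv\gtrsim|J|^C$ for all intervals $J$ in a fixed bounded set, uniformly in $j$.

Fix $\e>0$ and a ball of radius $2\rho$ compactly contained in $O$. Let $O_i$ be the concentric ball of radius $(1+2^{-i})\rho$, and let $\varphi_i$ be a cut-off between $O_{i+1}$ and $O_i$. Put
\[
k_i=k+(2-2^{-i})\e,\qquad Y_i=|O_i\cap\{w_j\ge k_i\}|.
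\]
By \eqref{eq:kin}, the field $\mathbf A_i=\int_{k_i}^{w_j\vee k_i}b_j\otimes b_j\,dv$ satisfies
\[
\dv\mathbf A_i=-b_j(k_i)m_j^{k_i}-\int_{k_i}^{\infty}b_j'(v)m_j^v\,dv,
\]
where $m_j^v=0$ for $v>\|w_j\|_{L^\infty}$. So \eqref{eq:cacc} gives $\|\dv(\varphi_i\mathbf A_i)\|_{\mathcal M}\lesssim2^iY_i$. By \eqref{eq:serre},
\[
Y_{i+1}\le C^{i+1}Y_i^{d/(d-1)},
\]
with $C$ independent of $i$ and $j$. As $j\to\infty$ we have $Y_0\to0$. For large $j$ the recursion then forces $Y_i\to0$, so $w_j\le k+2\e$ a.e.\ on the ball of radius $\rho$.
\end{proof}

\end{document}
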